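\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fk}{\mathfrak}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{keylemma}{Key Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\begin{document}

\title{Measure rigidity of unipotent flows on laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a real algebraic group act continuously on a locally compact space, and let $\mu$ be an ergodic probability measure for a unipotent subgroup. We show that either $\mu$ is homogeneous along the orbits, or it corresponds to a non-invariant harmonic measure for a subgroup of real rank one. We deduce that Ratner's classification of measures holds on every compact lamination by orbits which has zero transverse entropy.
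\end{abstract}

\maketitle

\section{Introduction}

On a compact hyperbolic surface the horocycle flow is minimal, by a theorem of G.A. Hedlund \cite{Hedlund}, and uniquely ergodic, by a theorem of H. Furstenberg \cite{F73}. The general form of this rigidity is due to M. Ratner \cite{R90,R91}: on a homogeneous space $G/\Gamma$, an ergodic probability measure of a unipotent flow is carried by a single orbit of its stabilizer.

\medskip

If the surface is replaced by a lamination with hyperbolic or locally symmetric leaves, the bundle of leafwise frames still carries an action of $G$, but this action is no longer transitive. M. Mart\'{\i}nez, S. Matsumoto and A. Verjovsky asked in \cite{MMV} how much rigidity survives. Hedlund's theorem holds for minimal compact laminations by hyperbolic surfaces without simply connected leaves, as shown by F. Alcalde Cuesta, F. Dal'Bo, Mart\'{\i}nez and Verjovsky \cite{ADMV1}; see \cite{Matsumoto} for codimension one. Furstenberg's theorem holds for minimal Riemannian foliations \cite{ADMV2} and for certain projective bundles \cite{BGM,BEW}. These results concern the group $PSL(2,\R)$, and each of them restricts the leaves or the transverse structure.

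\medskip

Here we extend Ratner's classification of measures, for every real algebraic group and with no restriction on the action. Throughout the paper:
\begin{itemize}
\item $G$ is the identity component of a real linear algebraic group, acting continuously on a locally compact second countable Hausdorff space $X$;
\item $H\subset G$ is generated by unipotent one-parameter subgroups;
\item $\mu$ is an $H$-invariant ergodic probability measure on $X$, and $S$ is the identity component of its stabilizer in $G$.
\end{itemize}
Lie algebras are denoted by the corresponding gothic letters.

\begin{definition}
The measure $\mu$ is \emph{leafwise homogeneous} if for every $\eta>0$ there are a compact set $E$ with $\mu(E)>1-\eta$ and a neighborhood $O$ of the identity in $G$ such that
$$x\in E,\quad gx\in E,\quad g\in O\quad\Longrightarrow\quad g\in S.$$
\end{definition}

In this case a set of full measure meets each $G$-orbit in countably many $S$-orbits. On a lamination, $\mu$ is thus carried by a measurable sublamination whose leaves are $S$-orbits, and it is Haar measure along them. On $G/\Gamma$, ergodicity leaves a single orbit, which is Ratner's conclusion. Nothing can be said in the transverse direction, since any $S$-space can be induced to $G$.

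Our main result says that there is only one obstruction to homogeneity:

\begin{theorem}\label{main}
At least one of the following holds:
\begin{itemize}
\item[(a)] The measure $\mu$ is leafwise homogeneous.
\item[(b)] There are a subalgebra $\fk q=\fk l\ltimes\fk i$ of $\fk g$, with $\fk l$ simple of real rank one, and a proper parabolic subalgebra $\fk p\subset\fk l$, such that $\fk s=\fk p\ltimes\fk i$.
\end{itemize}
\end{theorem}

In case (b), let $P\subset L$ be the connected subgroups with Lie algebras $\fk p\subset\fk l$. Then $\mu$ is invariant under $P$ but not under $L$. Averaging over a maximal compact subgroup of $L$ turns such a measure into a harmonic measure for the $L$-orbits which is not invariant (see \cite{F63,CM}).

\begin{corollary}\label{cases}
The measure $\mu$ is leafwise homogeneous in each of the following cases:
\begin{itemize}
\item[(i)] For every $P\subset L\subset G$ as above, all $P$-invariant probability measures on $X$ are $L$-invariant. This holds in particular when $G$ is solvable.
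\item[(ii)] The group $S$ is unimodular.
\item[(iii)] The group $H$ is perfect.
\end{itemize}
\end{corollary}

The second alternative cannot be omitted, even for the laminations of \cite{ADMV1}.

\begin{example}
Let $\Gamma\subset G=PSL(2,\R)$ be a closed surface group, and let $\rho:\Gamma\to PSL(2,\R)$ have dense image and non-trivial kernel. The suspension $X=(G\times\mathbb P^1)/\Gamma$ is the unit tangent bundle of a minimal foliation without simply connected leaves. Let $\varphi:\partial\mathbb H\to\mathbb P^1$ be the measurable equivariant boundary map, and let $\mu$ be the image of the Haar measure of $G/\Gamma$ under $g\mapsto(g,\varphi(g^{-1}\infty))$. This measure is ergodic for the horocycle flow, and $S$ is the affine group.

If $\mu$ were leafwise homogeneous, $\varphi$ would be injective on a set of positive measure. It would then be injective on the $\Gamma$-translates of this set, some of which have almost full measure by Lebesgue's density theorem. This is impossible, because $\varphi$ is invariant under the kernel of $\rho$.
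\end{example}

In this example the holonomy is expanding. Our second result says that the obstruction needs transverse entropy, in the sense of \'E. Ghys, R. Langevin and P. Walczak \cite{GLW}. The definitions are recalled in Section~\ref{Spre}.

\begin{theorem}\label{zero}
If $X$ is a compact $G$-lamination with zero transverse entropy, then $\mu$ is leafwise homogeneous.
\end{theorem}

This applies to the frame bundles of Riemannian foliations and of equicontinuous laminations with locally symmetric leaves, and to suspensions of actions of cocompact lattices with subexponential complexity. Only continuity is required in the transverse direction. Ratner's theorem is not used in the proofs of Theorems~\ref{main} and~\ref{zero}, and its cocompact case is the case where the transversal is a point.

Theorem~\ref{main} also describes the joinings of a unipotent action with an arbitrary one. For horocycle flows this goes back to \cite{R83}.

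\begin{corollary}\label{joinings}
Let $\Gamma\subset G$ be a lattice, and let a connected unipotent subgroup $V\subset G$ act continuously on a compact metric space $X'$. For every $V$-invariant ergodic probability measure on $G/\Gamma\times X'$, there is a closed subgroup $S_0\subset G$ such that the conditional measure on almost every fiber $G/\Gamma\times\{x'\}$ is $S_0$-invariant and carried by finitely many $S_0$-orbits.
\end{corollary}

For $G=PSL(2,\R)$, Theorem~\ref{main} reduces to the classical shearing of horocycles, and it does not decide the minimality question of \cite{MMV}. In general we use Ratner's polynomial divergence, in the form given to it by G.A. Margulis and G.M. Tomanov \cite{MT}. The semisimple part of $S$ is treated as in M. Einsiedler's paper \cite{E}. The proofs in \cite{R90,MT} use the homogeneity of the space to obtain invariance under an opposite unipotent group. This invariance fails in the example above, and we replace that step by a first order study of the divergence along the unipotent radical of $S$.

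Exceptions of rank one also occur in the theorem of A. Nevo and R.J. Zimmer \cite{NZ}, which concerns arbitrary $G$-spaces but starts from a stationary measure, and in the low entropy method \cite{EL}. The rigidity results of \cite{EM,BEFR,Solan} for non-homogeneous smooth systems describe the directions transverse to the group orbits, and so are complementary to ours.

\medskip

Theorem~\ref{main} is reduced to three propositions in Section~\ref{Smain}. Two of them are dynamical and are proved in Section~\ref{Skey}. The third, proved in Section~\ref{Salg}, is purely algebraic. Section~\ref{Szero} contains the proof of Theorem~\ref{zero}.

\section{Preliminaries and notation}\label{Spre}

After adding a fixed point at infinity, we may assume that $X$ is compact. We fix an algebraic embedding $G\subset GL(N,\R)$. Unipotent subgroups are always connected, and boldface letters denote complex algebraic groups. We refer to \cite{Borel} for standard facts about them.

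\subsection*{The stabilizer}
Since algebraic subalgebras generate an algebraic subalgebra, $\fk s$ contains a largest one, $\fk s_a$. Let $\fk s_a=\fk r\ltimes\fk w$ be its algebraic Levi decomposition, so that $\fk r$ is reductive and $\fk w$ is the Lie algebra of the unipotent radical. Let $\fk j$ be the sum of the noncompact simple ideals of $\fk r$. The corresponding connected groups are $S_a$, $W$ and $J$. The group $S$ normalizes $S_a$ and $W$. Every nilpotent matrix of $\fk s$ lies in $\fk j+\fk w$, hence $H\subset JW$.

We fix a $J$-invariant complement $\fk m$ of $\fk s$ in $\fk g$, a small closed ball $\fk m_0\subset\fk m$ around $0$ with $\exp\fk m_0\cap S=\{e\}$, and a compact symmetric neighborhood $\Omega$ of $e$ in $S$.

We will use the Mautner phenomenon in the following form \cite[Theorem 1.1]{Moore}: in a unitary representation of $S$, a vector fixed by a unipotent subgroup $V$ is fixed by the normal closure of $V$ in $S$.

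\subsection*{Returns}
A \emph{return} of a set $E\subset X$ is an element $g\in G$ such that $gE\cap E\neq\emptyset$. We say that \emph{small returns} have a given property if, for every $\eta>0$, there is a compact set $E$ with $\mu(E)>1-\eta$ all of whose returns close enough to $e$ have this property. Thus $\mu$ is leafwise homogeneous if and only if small returns lie in $S$.

\subsection*{Boxes}
Let $V$ be a unipotent group, with Haar measure $|\cdot|$. Consider a decomposition $\fk v=\bigoplus_{\lambda>0}\fk v_\lambda$ such that $[\fk v_\lambda,\fk v_{\lambda'}]\subset\bigoplus_{\nu\geq\lambda+\lambda'}\fk v_\nu$. Let $\delta_R$ be multiplication by $R^\lambda$ on $\fk v_\lambda$, and let $\cB$ be the open unit ball of a Euclidean norm for which the decomposition is orthogonal. The \emph{boxes} are the sets $B_R=\exp\delta_R\cB$, for $R\geq1$. They increase with $R$, and $|B_R|=R^d|B_1|$ for some $d$.

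By the Campbell--Hausdorff formula, the polynomial group laws
$$\xi*_R\xi'=\delta_R^{-1}\log(\exp\delta_R\xi\,\exp\delta_R\xi')$$
converge to a group law $*$ as $R\to\infty$. Hence the boxes are F\o lner sets and $B_R^{-1}B_R\subset B_{CR}$ for some $C$. The maximal inequality and the pointwise ergodic theorem therefore hold for averages over boxes \cite{Calderon,Tempelman}.

The \emph{natural boxes} are obtained by taking for $\fk v_k$ a complement of the $(k+1)$-th term of the lower central series in the $k$-th one. In this case $\fk v_1$ generates the Lie algebra of $(\fk v,*)$, and each automorphism of $V$ maps $B_R$ into $B_{CR}$, for some $C$ independent of $R$. Moreover, let $D_R$ be the open ball of radius $R$ around $e$ for a right-invariant Riemannian metric on $V$. By a theorem of Y. Guivarc'h \cite{Guivarch}, there is $c\geq1$ such that
\begin{equation}\label{ballbox}
B_R\subset D_{cR}\quad\text{and}\quad D_R\subset B_{cR}\qquad\text{for all }R\geq1.
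\end{equation}

\subsection*{Generic points}
Let $V\subset S$ be unipotent. A point $x$ is \emph{generic} for $V$ if its averages over the natural boxes converge to a $V$-ergodic measure $\mu_x$. Generic points form a $V$-invariant set of full measure, $\mu_{vx}=\mu_x$ for $v\in V$, and $\mu=\int\mu_x\,d\mu(x)$ is the ergodic decomposition.

\begin{lemma}\label{generic}
{\rm (i)} If $g$ normalizes $V$ and both $x$ and $gx$ are generic, then $\mu_{gx}=g\mu_x$.

{\rm (ii)} For almost every $x$, the identity component of the stabilizer of $\mu_x$ is contained in $S$.
\end{lemma}

\begin{proof}
Since $gB_Rg^{-1}\subset B_{CR}$, we have $g\mu_x\leq C^d\mu_{gx}$. Both measures are $V$-invariant and the second one is ergodic, which gives (i).

Let $\fk s_x$ be the Lie algebra of the stabilizer of $\mu_x$. By the Mautner phenomenon, $S$ preserves the $\sigma$-algebra of $V$-invariant sets. Hence, for each $s\in S$, we have $\mu_{sx}=s\mu_x$ and $\fk s_{sx}=\Ad(s)\fk s_x$ almost everywhere. A recurrent point of a unipotent flow on a Grassmannian is fixed. By Poincar\'e recurrence the map $x\mapsto\fk s_x$ is therefore $H$-invariant, so it is almost everywhere constant. The group generated by its value preserves almost every $\mu_x$, and hence $\mu$.
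\end{proof}

\subsection*{Laminations}
We call $X$ a \emph{$G$-lamination} if it is covered by \emph{flow boxes}. These are open sets onto which the action maps some product $O\times\mathcal T$ homeomorphically, where $O$ is a ball around $e$ and $\mathcal T\subset X$ is a transversal. The sets $Ot$, $t\in\mathcal T$, are the \emph{plaques}. We fix a finite regular cover by flow boxes: each one is relatively compact in a larger one, and each plaque meets at most one plaque of any other box.

The lamination has \emph{zero transverse entropy} if for every $\varepsilon>0$ there are Borel partitions of the union of the transversals, indexed by $n$ and having $e^{o(n)}$ elements, with the following property. The images of two points of the same element under a chain of at most $n$ changes of chart are $\varepsilon$-close, whenever both are defined. This is the vanishing of the geometric entropy of \cite{GLW}.

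\section{Unipotent actions on an arbitrary space}\label{Smain}

Theorem~\ref{main} follows from the next three statements, which are proved in Sections~\ref{Skey} and~\ref{Salg}.

\begin{proposition}\label{semisimple}
Small returns which belong to $\exp\fk m_0$ centralize $J$.
\end{proposition}

\begin{proposition}\label{radical}
Either small returns normalize $W$, or there is $F\in\fk g$ such that
\begin{equation}\label{F}
[F,\fk j]=0,\qquad[F,\fk w]\subset\fk s_a,\qquad[F,\fk w]\not\subset\fk w.
\end{equation}
\end{proposition}

\begin{proposition}\label{algebra}
If some $F\in\fk g$ satisfies \eqref{F}, then alternative {\rm (b)} holds.
\end{proposition}

We also need the usual way of making a return transverse to $S$ (compare \cite{E}).

\begin{lemma}\label{transverse}
Let $\cZ\subset G$. If the small returns which belong to $\exp\fk m_0$ lie in $\cZ$, then small returns lie in $\Omega\,(\cZ\cap\exp\fk m_0)\,\Omega$.
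\end{lemma}

\begin{proof}
Fix a small closed ball $\Omega'$ around $e$ in the interior of $\Omega$. For $g$ near $e$ and $s\in\Omega'$, write $gs^{-1}=s'^{-1}z$, with $s'\in\Omega$ and $z\in\exp\fk m_0$. As $g\to e$, the element $z$ tends to $e$ uniformly, and the map $s\mapsto s'$ tends to the identity in the $C^1$ topology.

Let $E_0$ be a set given by the hypothesis. Let $E$ be a compact set of points $x$ for which $\{s\in\Omega:sx\notin E_0\}$ has Haar measure less than $|\Omega'|/4$. By Fubini's theorem, we can take $\mu(E)$ close to $1$ if $\mu(E_0)$ is. If $x,gx\in E$ and $g$ is close enough to $e$, there is $s\in\Omega'$ such that both $sx$ and $s'gx=zsx$ lie in $E_0$. Then $z\in\cZ$, and $g=s'^{-1}zs$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $U\subset J$ be a unipotent one-parameter subgroup which projects non-trivially to every simple factor, or $U=\{e\}$ if $J$ is trivial. The group $V=UW$ is unipotent. Its normal closure in $S$ contains $JW\supset H$, so $\mu$ is $V$-ergodic.

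Assume that (b) fails. By the three propositions, the small returns which belong to $\exp\fk m_0$ centralize $J$ and normalize $W$, so they normalize $V$. By Lemma~\ref{generic}(i) they preserve $\mu$. Being close to $e$, they lie in $S\cap\exp\fk m_0=\{e\}$. Lemma~\ref{transverse} with $\cZ=\{e\}$ shows that small returns lie in $S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cases}]
Condition (i) excludes (b). So does (ii), because $\fk p$ is not unimodular and acts on the $\fk l$-module $\fk i$ with zero trace. In case (iii), the quotient of $JW$ by the normal closure of $U$ is nilpotent, so this normal closure contains $H$. The previous proof then works with $V=U$, using only Proposition~\ref{semisimple}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{joinings}]
Apply Theorem~\ref{main} to the action of $G\times V$ on $G/\Gamma\times X'$, taking for $H$ the diagonal copy of $V$. In case (b) the simple group $L$ lies in $G$, so almost all the conditional measures are $P$-invariant. By a theorem of S. Mozes \cite{Mozes}, a $P$-invariant probability measure on $G/\Gamma$ is $L$-invariant. This would give $L\subset S$, so (a) holds.

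Let $S_0$ be the identity component of $S\cap G$. The conditional measures are $S_0$-invariant and carried by countably many $S_0$-orbits. Since $H$ normalizes $S_0$, the conditional mass of the $S_0$-orbit of a point is an $H$-invariant function. It is therefore constant, and there are finitely many orbits.
\end{proof}

\section{Divergence of nearby unipotent orbits}\label{Skey}

Let $V\subset S$ be a unipotent subgroup, not necessarily ergodic, with a system of boxes $B_R$. By Chevalley's theorem, $V$ is the stabilizer of a vector $p$ in an algebraic representation of $G$. The orbit $Gp$ is a locally closed submanifold, identified with $G/V$.

Fix a complement $\fk c$ of $\fk v$ in $\fk g$. A \emph{section} is a set $\Sigma=\exp\{Z\in\fk c:|Z|<\varepsilon\}$ with $\varepsilon\leq\varepsilon_0$. We take $\varepsilon_0$ so small that, even for the radius $2\varepsilon_0$, multiplication $\Sigma\times V\to G$ is an analytic diffeomorphism onto an open set.

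Given $g\in G$, we write $vg=h(v)\theta(v)$, with $h(v)\in\Sigma$ and $\theta(v)\in V$, whenever $vg\in\Sigma V$. The map $\theta$ matches the points of two nearby $V$-orbits. After decreasing $\varepsilon_0$, independently of $g$, we have:
\begin{equation}\label{theta}
\theta\text{ is injective},\qquad\|d\theta\|\leq2,\qquad\det d\theta\geq1/2,
\end{equation}
where $d\theta$ is measured in the right-invariant metric. Indeed, $\theta(v)=\theta(v')$ implies $h(v)^{-1}V=h(v')^{-1}V$. Since $\Sigma=\Sigma^{-1}$, this gives $h(v)=h(v')$ and $v=v'$. Next, for $u\in V$ near $e$, the element $\theta(uv)\theta(v)^{-1}$ is the $V$-component of $uh(v)$. In the right-invariant trivialization, $d\theta_v$ is therefore a continuous function of $h(v)$ alone, equal to the identity when $h(v)=e$.

\begin{definition}
A sequence $g_n\to e$ is \emph{$C$-controlled}, with radii $R_n\to\infty$, if
$$B_{R_n}g_n\subset\Sigma B_{CR_n}.$$
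\end{definition}

For such a sequence, the polynomial maps
$$\Phi_n(\xi)=\exp(\delta_{R_n}\xi)\,g_np,\qquad\xi\in\fk v,$$
have bounded degree and are uniformly bounded on $\cB$. We always pass to a subsequence along which they converge to a polynomial map $\Phi$. For $\xi\in\cB$, write $\Phi_n(\xi)=h_n(\xi)p$ with $h_n(\xi)\in\Sigma$. Then $h_n$ converges uniformly to an analytic map $h:\cB\to\overline\Sigma$ with $h(0)=e$, which we call the \emph{drift}.

The following is a version of the Basic Lemma of \cite{MT}.

\begin{keylemma}
For all $C\geq1$ and $\eta>0$ there is $\eta'>0$ with the following property. Every Borel set $K$ with $\mu(K)>1-\eta'$ contains a compact set $E$, with $\mu(E)>1-\eta$, such that for every section and every $C$-controlled sequence of returns of $E$:
\begin{itemize}
\item[(i)] the drift takes its values in $S$;
\item[(ii)] for $\xi$ in a subset of $\cB$ of positive measure, $h_n(\xi)$ is a return of $K$ for infinitely many $n$.
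\end{itemize}
\end{keylemma}

\begin{proof}
\emph{Step 1.} We choose $E$ and prove (ii). By Lusin's theorem there is a compact set $K'\subset K$, with $\mu(K')>1-2\eta'$, which consists of generic points satisfying Lemma~\ref{generic}(ii) and on which $x\mapsto\mu_x$ is continuous. Put $\kappa=1/(8C^d)$. If $\eta'$ is small, the maximal inequality gives a compact set $E\subset K'$ with $\mu(E)>1-\eta$ and
$$|\{v\in B_R:vx\notin K'\}|\leq\kappa|B_R|\qquad\text{for all }x\in E,\ R\geq1.$$

Let $x_n,g_nx_n\in E$, and let $\theta_n$ be the map $\theta$ associated with $g_n$. By \eqref{theta} and the control, the proportion of $v\in B_{R_n}$ for which $vg_nx_n$ or $\theta_n(v)x_n$ is outside $K'$ is at most $\kappa+2\kappa C^d\leq1/2$. Hence there is a set $\Xi\subset\cB$ of positive measure such that, for each $\xi\in\Xi$ and infinitely many $n$, the two points
$$y_n=\theta_n(v)x_n\quad\text{and}\quad h_n(\xi)y_n=vg_nx_n,\qquad v=\exp\delta_{R_n}\xi,$$
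belong to $K'$.

\medskip

\noindent\emph{Step 2.} We show that the drift normalizes $V$. For $A\in\fk v$ we have
$$\exp(A)\,\Phi_n(\xi)=\Phi_n\big((\delta_{R_n}^{-1}A)*_{R_n}\xi\big)\longrightarrow\Phi(\xi).$$
So $V$ fixes $h(\xi)p$, that is, $h(\xi)^{-1}Vh(\xi)=V$.

\medskip

\noindent\emph{Step 3.} We may assume that $x_n\to x\in E$, and then $g_nx_n\to x$. Let $\xi\in\Xi$, and let $y$ be a limit of the points $y_n$ found in Step 1. Both $y$ and $h(\xi)y$ lie in $K'$. Since $\mu_{y_n}=\mu_{x_n}$ and $\mu_{h_n(\xi)y_n}=\mu_{g_nx_n}$, continuity gives $\mu_y=\mu_x=\mu_{h(\xi)y}$. By Step 2 and Lemma~\ref{generic}(i), $h(\xi)$ lies in the stabilizer $S_x$ of $\mu_x$.

The analytic map $\xi\mapsto h(\xi)S_x\in G/S_x$ is thus constant on $\Xi$, and hence on $\cB$. Since $h(\cB)$ is connected and contains $e$, Lemma~\ref{generic}(ii) shows that $h(\cB)\subset S$.
\end{proof}

For the natural boxes, control is automatic.

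\begin{lemma}\label{control}
Take the natural boxes of $V$ and put $C=3c^2$, with $c$ as in \eqref{ballbox}. For any section, every sequence $g_n\to e$ outside the normalizer of $V$ has a $C$-controlled subsequence with non-constant drift.
\end{lemma}

\begin{proof}
Let $r_n$ be the supremum of the radii $r$ such that $D_rg_n\subset\Sigma V$. It is finite, because the polynomial map $v\mapsto vg_np$ is not constant. It tends to infinity, because $g_n\to e$. Integrating \eqref{theta} along the geodesics issuing from $e$, and using $\theta_n(e)\to e$, we obtain $\theta_n(D_{r_n})\subset D_{3r_n}$ for large $n$. By \eqref{ballbox}, the sequence is $C$-controlled with radii $R_n=r_n/c$.

There is $v_n\in D_{2r_n}\subset B_{CR_n}$ such that $v_ng_np\notin\Sigma p$. Since $\Sigma p$ is a neighborhood of $p$ in $Gp$, the quantity $|\Phi_n-p|$ is bounded below at some point of a fixed bounded set. Hence $\Phi$ is not constant.
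\end{proof}

\begin{proof}[Proof of Proposition \ref{semisimple}]
The group $J$ is generated by finitely many unipotent one-parameter subgroups, so it is enough to treat one of them, $V=\{u_t\}$. Take $\fk c\supset\fk m$, and a section whose radius $\varepsilon$ is smaller than that of $\fk m_0$. Let $E$ be given by the Key Lemma with $C=1$.

Suppose that $g_n=\exp Z_n$ are returns of $E$, where $Z_n\in\fk m$ tends to $0$ and is not fixed by $\Ad V$. We have $u_tg_n=\exp(\Ad(u_t)Z_n)\,u_t$. Choose $R_n$ so that
$$\sup_{|t|<R_n}|\Ad(u_t)Z_n|=\varepsilon/2.$$
The sequence is then $1$-controlled, and its drift is non-constant with values in $\exp\fk m_0$. This contradicts the Key Lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{radical}]
Suppose that the first alternative fails. Then, for some $\eta>0$, every compact set of measure greater than $1-\eta$ has returns $g_n\to e$ which do not normalize $W$. Take $V=W$ with its natural boxes, $C$ from Lemma~\ref{control}, and $\eta'$ from the Key Lemma.

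Let $Z(J)$ be the centralizer of $J$. By Proposition~\ref{semisimple} and Lemma~\ref{transverse}, there are a set $K$ with $\mu(K)>1-\eta'$ and a section $\Sigma$ such that
\begin{equation}\label{K}
\text{the returns of $K$ which belong to $\Sigma$ lie in }\Omega\,(Z(J)\cap\exp\fk m_0)\,\Omega.
\end{equation}
Lemma~\ref{control} gives a controlled sequence of returns of the corresponding set $E$, with non-constant drift $h:\cB\to S$.

\medskip

\noindent\emph{Step 1.} We show that $h(\cB)\subset S_a$. The set
$$\mathcal C=h(\cB)W=\{g\in G:gp\in\Phi(\cB)\}$$
is semialgebraic, contains $e$ and lies in $S$. The same holds for the sets $(\mathcal C\mathcal C^{-1})^k$. They are analytic images of connected manifolds, so their Zariski closures are irreducible. For large $k$ these closures are therefore equal to one algebraic group. A semialgebraic set has the dimension of its Zariski closure, so $S$ contains an open subset of the real points of this group. Its Lie algebra thus lies in $\fk s$, hence in $\fk s_a$. As $\mathcal C$ is connected, $\mathcal C\subset S_a$.

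\medskip

\noindent\emph{Step 2.} We differentiate the drift. Let $A\in\fk w$, and let $A_1$ be its component in $\fk w_1$. Since $R\,\delta_R^{-1}A\to A_1$,
$$R_nA\,\Phi_n(\xi)=\frac{d}{dt}\Big|_{t=0}\Phi_n\big((tR_n\delta_{R_n}^{-1}A)*_{R_n}\xi\big)\longrightarrow\frac{d}{dt}\Big|_{t=0}\Phi\big((tA_1)*\xi\big)=:\partial_A\Phi(\xi).$$
The space $\fk w_1$ generates the Lie algebra of $(\fk w,*)$ and $\Phi$ is not constant, so one of the polynomials $\partial_A\Phi$ is nonzero. Choose $\xi$ as in part (ii) of the Key Lemma, outside the zero set of this polynomial. Along a subsequence, $h_n=h_n(\xi)$ is a return of $K$.

For $g\in G$, let $\psi(g):\fk w\to\fk g/\fk w$ be the linear map induced by $\Ad(g^{-1})$. Identify $\fk g/\fk w$ with $\fk gp$. Applying $h_n^{-1}$ to the previous formula gives
$$R_n\psi(h_n)A\longrightarrow h(\xi)^{-1}\partial_A\Phi(\xi).$$
By Step 1 the limit lies in $\fk s_a/\fk w$. So $R_n\psi(h_n)$ converges to a nonzero linear map from $\fk w$ to $\fk s_a/\fk w$.

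\medskip

\noindent\emph{Step 3.} By \eqref{K}, $h_n=s_n'z_ns_n$ with $s_n,s_n'\in\Omega$ and $z_n\in Z(J)\cap\exp\fk m_0$. We may assume that the three sequences converge. Since $h(\xi)\in S$, we have $z_n\to e$. Since $S$ normalizes $\fk w$ and $\fk s_a$, the maps $R_n\psi(z_n)$ also converge to a nonzero map $\psi_\infty:\fk w\to\fk s_a/\fk w$.

In the Lie algebra of $Z(J)$, choose a complement $\fk d$ of the normalizer of $\fk w$. Write $z_n^{-1}=\exp(F_n)\,\nu_n$, where $F_n\in\fk d$ tends to $0$, and $\nu_n\to e$ normalizes $W$. As maps from $\fk w$ to $\fk g/\fk w$,
$$R_n\ad F_n+O(R_n|F_n|^2)\longrightarrow\psi_\infty.$$
The linear map $\ad:\fk d\to\operatorname{Hom}(\fk w,\fk g/\fk w)$ is injective. Therefore $R_nF_n$ is bounded, and converges to an element $F\in\fk d$ which induces $\psi_\infty$. This element satisfies \eqref{F}.
\end{proof}

\section{Stabilizers and parabolic subgroups}\label{Salg}

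In this section we prove Proposition~\ref{algebra}. The measure plays no further role in the argument.

\begin{proof}[Proof of Proposition \ref{algebra}]
\emph{Step 1.} In this step all the Lie algebras are complexified. Let $\fk t+\fk n$ be a Borel subalgebra of $\fk r$, with $\fk t$ a Cartan subalgebra. Then $\fk b=\fk t+\fk n+\fk w$ is a Borel subalgebra of $\fk s_a$. We will enlarge it by one dimension.

The elements $F$ which satisfy the first two conditions of \eqref{F} form an $\fk r$-module, and it is completely reducible. Let $\fk f$ be an irreducible submodule which does not normalize $\fk w$, and let $F_0\in\fk f$ be a highest weight vector, of weight $\chi$.

Consider the trace form $\langle A,A'\rangle=\tr(AA')$. Its restriction to $\fk s_a$ has kernel $\fk w$, and the orthogonal of $\fk n$ in $\fk s_a$ is $\fk b$. For $F\in\fk f$, $A\in\fk w$ and $Z\in\fk r$ we have
\begin{equation}\label{trace}
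\langle[F,A],Z\rangle=\langle A,[Z,F]\rangle.
\end{equation}
Taking $F=F_0$ and $Z\in\fk n$ shows that $[F_0,\fk w]\subset\fk b$. Hence $\fk b'=\fk b+\C F_0$ is a subalgebra.

Since $[\fk f,\fk w]\not\subset\fk w$, the two sides of \eqref{trace} are not identically zero. It follows that $\chi\neq0$, and that the submodule $\fk f\cap\fk w^\perp$ is proper, hence zero. Choose $A\in\fk w$ with $\langle A,F_0\rangle\neq0$, and $Z\in\fk t$ with $\chi(Z)\neq0$. Then $\langle[F_0,A],Z\rangle\neq0$. In particular $F_0$ does not normalize $\fk w$, and by Lie's theorem $\fk b'$ is not solvable. Consequently $\fk b'=\fk b+[\fk b',\fk b']$ is algebraic, and $\fk b$ is a Borel subalgebra of $\fk b'$.

\medskip

\noindent\emph{Step 2.} Let $\mathbf B$ be the connected group with Lie algebra $\fk b$. Suppose that it is a Borel subgroup of two connected algebraic subgroups $\mathbf E_1$ and $\mathbf E_2$ of the Zariski closure $\mathbf G$ of $G$. Then it is also a Borel subgroup of the group that they generate. Indeed, $\mathbf E_i=K_i\mathbf B$ with $K_i$ compact, and the generated group is a finite product
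$$\mathbf E_1\mathbf E_2\cdots\mathbf E_1\mathbf E_2=K_1K_2\cdots K_1K_2\mathbf B,$$
in which $\mathbf B$ is cocompact.

There is therefore a largest connected algebraic subgroup $\mathbf E\subset\mathbf G$ having $\mathbf B$ as a Borel subgroup. It is also the largest one in which the Zariski closure of $S_a$ is parabolic. Hence it is defined over $\R$ and normalized by $S$. Let $\fk e$ be its real Lie algebra. By Step 1 we have $F_0\in\fk e_\C$. Taking a real or an imaginary part, we find $F\in\fk e$ satisfying \eqref{F}.

\medskip

\noindent\emph{Step 3.} We now find the factor of rank one. A bar denotes the image modulo the radical of $\fk e$, which is contained in $\fk s_a$. The subalgebra $\bar{\fk s}_a$ is parabolic, with Levi factor $\bar{\fk r}$ and nilradical $\bar{\fk w}$. Choose a maximal split torus in $\bar{\fk r}$, and simple restricted roots for which $\bar{\fk s}_a$ is the standard parabolic subalgebra $\fk p_I$ attached to a set $I$ of simple roots. Then $\bar{\fk j}$ is generated by the root spaces of the roots in the span of $I$.

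The elements of $\bar{\fk e}$ which commute with $\bar{\fk j}$ and bracket $\bar{\fk w}$ into $\fk p_I$ form a subspace invariant under the torus. It contains $\bar F\notin\fk p_I$. So it contains a nonzero vector $F'\in\bar{\fk e}_{-\alpha}$, where $\alpha$ is a positive root outside the span of $I$.

The simple root spaces generate all the positive ones, and $F'$ does not commute with $\bar{\fk e}_\alpha$. Hence $[F',A]\neq0$ for some simple root $\beta$ and some $A\in\bar{\fk e}_\beta$. As $F'$ commutes with $\bar{\fk j}$, we have $\beta\notin I$. So $A\in\bar{\fk w}$ and $[F',A]\in\fk p_I$.

If $\alpha\neq\beta$, then $\beta-\alpha$ is a negative root occurring in $\fk p_I$, so $[F',A]\in\bar{\fk j}$. But the identity \eqref{trace}, for the Killing form of $\bar{\fk e}$, shows that $[F',A]$ is orthogonal to $\bar{\fk j}$, on which this form is non-degenerate. Therefore $\alpha=\beta$ is simple. It is orthogonal to $I$, since $F'$ commutes with the coroots of $I$.

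It follows that the Levi factor of $\fk p_{I\cup\{\alpha\}}$ has a simple ideal $\fk l$ of real rank one, with simple root $\alpha$. Let $\fk q_a\subset\fk e$ be the preimage of $\fk p_{I\cup\{\alpha\}}$. We obtain a surjection $\pi:\fk q_a\to\fk l$ such that $\fk s_a=\pi^{-1}(\fk p)$, where $\fk p$ is a proper parabolic subalgebra of $\fk l$.

\medskip

\noindent\emph{Step 4.} It remains to pass from $\fk s_a$ to $\fk s$. There are finitely many subalgebras between $\fk s_a$ and $\fk e$, so the connected group $S$ normalizes $\fk q_a$. It also normalizes $\ker\pi$, which is the largest ideal of $\fk q_a$ contained in $\fk s_a$. Thus $\fk q=\fk s+\fk q_a$ is a subalgebra, and it acts on $\fk l$ by derivations. These are inner, so $\pi$ extends to a homomorphism $\pi:\fk q\to\fk l$.

The algebra $\pi(\fk s)$ contains $\fk p$ and normalizes it, so $\pi(\fk s)=\fk p$. Therefore $\pi^{-1}(\fk p)=\fk s+\fk s_a=\fk s$. By Levi's theorem $\pi$ has a section, and (b) holds with $\fk i=\ker\pi$.
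\end{proof}

\section{Laminations with zero transverse entropy}\label{Szero}

To prove Theorem~\ref{zero} we must exclude alternative (b), which we assume throughout this section. We follow the plan of the entropy argument of \cite{MT}, which builds on \cite{LY}. The transverse direction is handled by Lemma~\ref{information}.

Let $a_t=\exp tY$ be a diagonalizable one-parameter subgroup of $L$ such that $\fk p$ is the sum of the eigenspaces of $\ad Y$ in $\fk l$ with non-negative eigenvalues. The superscripts $-$, $0$ and $+$ refer to the sign of the eigenvalues of $\ad Y$. We write $G^\pm=\exp\fk g^\pm$ and $Q^\pm=\exp\fk q^\pm$, and $G^0$ is the centralizer of $Y$. The measure $\mu$ is invariant under $a_t$ and $Q^+$, but not under $Q^-$. Since $Y$ has zero trace on every $\fk l$-module,
$$\lambda:=\tr(\ad Y|_{\fk q^+})=-\tr(\ad Y|_{\fk q^-}).$$

The next proposition holds for any space $X$.

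\begin{proposition}\label{stable}
There is a set of full measure all of whose returns in $G^-$ belong to $Q^-$.
\end{proposition}

\begin{proof}
Take $V=Q^+$, with the boxes given by the eigenspaces of $\ad Y$, so that $\delta_R=\Ad a_{\log R}$. Let $\fk c^+$ be an $\ad Y$-invariant complement of $\fk v$ in $\fk g^+$, and put $\fk c=\fk g^-+\fk g^0+\fk c^+$. Multiplication identifies $G^-\times G^0\times\exp\fk c^+\times V$ with an open subset of $G$, and conjugation by $a_t$ respects the four factors. Since $\fk c^+\cap\fk s=0$, we can take a section, of radius $\varepsilon$, such that $\Sigma\cap\exp\fk c^+\cap S=\{e\}$.

Let $E_k$ be given by the Key Lemma with $C=3$ and $\eta=2^{-k}$. Let $X_0$ be the set of points whose forward orbit under $a_t$ visits $E_k$ with a frequency tending to $1$ as $k\to\infty$. It has full measure by Birkhoff's theorem. Let $x,gx\in X_0$ with $g\in G^-$. For some $k$ there are times $t_n\to\infty$ at which both orbits are in $E_k$. The elements $g_n=a_{t_n}ga_{-t_n}$ are then returns of $E_k$, and they tend to $e$.

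\medskip

\noindent\emph{Step 1.} We show that $vg\in G^-G^0V$ for all $v\in V$ near $e$. For small $\zeta\in\fk v$, let $m(\zeta)\in\fk c^+$ be the logarithm of the third component of $\exp(\zeta)g$. Suppose that the germ of $m$ is not zero. Let $\rho_n$ be the least $\rho>0$ such that
$$\sup_{\xi\in\cB}|\Ad(a_{t_n})\,m(\delta_\rho\xi)|=\varepsilon/2.$$
Then $\rho_n\to0$. Put $R_n=e^{t_n}\rho_n$, and consider
$$\exp(\delta_{R_n}\xi)\,g_n=a_{t_n}\exp(\delta_{\rho_n}\xi)\,g\,a_{-t_n},\qquad\xi\in\cB.$$

Its first two components tend to $e$ uniformly, and the logarithm of the third one has supremum norm $\varepsilon/2$. Since $g_n\to e$, this forces $R_n\to\infty$. Its conjugate by $a_{-\log R_n}$ is $\exp(\xi)\,a_{-\log\rho_n}\,g\,a_{\log\rho_n}$, which tends to $\exp\xi$ uniformly. Hence its fourth component lies in $B_{2R_n}$ for large $n$. The sequence $g_n$ is therefore $3$-controlled, and its drift is non-constant with values in $\Sigma\cap\exp\fk c^+$. This contradicts the Key Lemma.

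\medskip

\noindent\emph{Step 2.} Let $\cZ$ be the Zariski closure of $G^-G^0V$ in $G$, and let $M=\{g'\in G:\cZ g'=\cZ\}$. By Step 1, $g\in M$. The elements $\exp Z$, with $Z\in\fk q$ small, also satisfy the conclusion of Step 1. So the Lie algebra $\fk q'$ of $M$ contains $\fk q$.

The product map $\mathbf G^-\times\mathbf G^0\times\mathbf G^+\to\mathbf G$ is an open immersion of varieties. Hence $\cZ$ coincides with $G^-G^0V$ near $e$. As $M\subset\cZ$, we get $\fk q'^+=\fk q^+$. So $Y$ has no positive eigenvalue on the $\fk l$-module $\fk q'/\fk q$, and therefore no negative one. The group $M\cap G^-$ is algebraic and unipotent, hence connected, so it equals $Q^-$. Thus $g\in Q^-$.
\end{proof}

Put $T=a_1$. We write $\mathrm H(\cdot\mid\cdot)$ for conditional entropy, and we identify a map with the partition into its level sets.

\begin{lemma}\label{information}
Let $\cP$ be a finite partition, $\zeta$ a measurable partition with $T\zeta=\zeta\vee T\cP$, and $f$ a measurable map from $X$ to a separable metric space. Assume that for every $\varepsilon>0$ there are partitions $\cQ_n$ with $e^{o(n)}$ elements such that, for $0\leq j\leq n$, the map $f\circ T^{-j}$ varies by at most $\varepsilon$ on each atom of $T^j\zeta\vee\cQ_n$. Then
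$$\mathrm H(T\cP\mid\zeta\vee f)=\mathrm H(T\cP\mid\zeta).$$
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the preimage under $f$ of a finite partition whose boundaries are negligible for $f_*\mu$, and let $\eta>0$. The atom of $T^j\zeta\vee\cQ_n$ determines that of $T^j\mathcal R$ outside a set whose measure tends to $0$ with $\varepsilon$, uniformly in $j$ and $n$. For small $\varepsilon$ we thus have $\mathrm H(T^j\mathcal R\mid T^j\zeta\vee\cQ_n)\leq\eta$. Therefore
\begin{align*}
n\,\mathrm H(T\cP\mid\zeta)=\mathrm H(T^n\zeta\mid\zeta)
&\leq\mathrm H(\cQ_n)+\sum_{j<n}\mathrm H(T^{j+1}\cP\mid T^j\zeta\vee\cQ_n)\\
&\leq o(n)+n\,\mathrm H(T\cP\mid\zeta\vee\mathcal R)+n\eta.
\end{align*}
Hence $\mathrm H(T\cP\mid\zeta)=\mathrm H(T\cP\mid\zeta\vee\mathcal R)$. We conclude by refining $\mathcal R$ and using the martingale convergence theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
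We show that $\mu$ is $Q^-$-invariant, which contradicts (b). Replacing $Y$ by a small positive multiple, we can choose a small ball $O\subset G^-G^0G^+$ around $e$, and then a finite partition $\cP$, such that:
\begin{enumerate}
\item to each $A\in\cP$ is assigned a flow box which contains $OA$ and $a_{[-1,1]}A$;
\item two points of $A$ are in the same plaque of this box if and only if they differ by an element of $O$;
\item if $x,gx\in A$ and $g\in a_1Oa_{-1}\cup a_{-1}Oa_1$, then $g\in O$;
\item the set of points which can be moved out of their atom by an element of $G$ at distance less than $r$ from $e$ has measure at most a constant times $r$.
\end{enumerate}
The first three conditions hold for any sufficiently fine partition, since $X$ is compact and the action is locally free. For the last one, cut $X$ by finitely many continuous functions which are Lipschitz along the orbits, at values where their distribution functions are differentiable.

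In the flow box assigned to the atom of $x$, write $x=\gamma(x)\tau(x)$, with $\gamma(x)\in G$ and $\tau(x)$ in the transversal. Let $\sigma(x)=G^-\gamma(x)\in G^-\backslash G$, and put
$$\zeta_0=\bigvee_{n\geq0}T^{-n}\cP,\qquad\zeta_1=\zeta_0\vee\tau,\qquad\zeta_2=\zeta_1\vee\sigma.$$
By (2) and (3), two points of a common plaque remain in a common plaque, in both directions of time, as long as they have the same itinerary. Hence $T\zeta_i=\zeta_i\vee T\cP$ for $i=0,1,2$.

\medskip

\noindent\emph{Step 1.} We show that $\mathrm H(T\cP\mid\zeta_0)\geq\lambda$. Let $A$ be an atom of $\bigvee_{j=0}^nT^{-j}\cP$, and let $O'$ be a ball of $Q^+$ with $O'O'^{-1}\subset O$. If $v,v'\in O'$ and $vx,v'x\in A$, then $a_nv'v^{-1}a_{-n}\in O$ by (3). Since $\mu$ is $Q^+$-invariant,
$$|O'|\,\mu(A)=\int|\{v\in O':vx\in A\}|\,d\mu(x)\leq e^{-\lambda n}|O\cap Q^+|.$$
Hence $\mathrm H(T\cP\mid\zeta_0)$, which is the entropy of $T$ with respect to $\cP$, is at least $\lambda$.

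\medskip

\noindent\emph{Step 2.} We show that $\mathrm H(T\cP\mid\zeta_2)=\mathrm H(T\cP\mid\zeta_0)$. On an atom of $T^j\zeta_0$, the map $\tau\circ T^{-j}$ is obtained from $\tau$ by a fixed chain of $j$ changes of chart. As the transverse entropy is zero, Lemma~\ref{information} applies to $\zeta_0$ and $\tau$.

It also applies to $\zeta_1$ and $\sigma$, with a partition $\cQ_n=\cQ$ of small diameter which does not depend on $n$. Indeed, let $x$ and $gx$, with $g\in O$, lie in one atom of $T^j\zeta_1\vee\cQ$. Then $g$ is close to $e$, and $a_nga_{-n}\in O$ for all $n\geq-j$. Thus $g=g^-g^0$, with $g^-\in G^-$ and $g^0\in G^0$ close to $e$. The values of $\sigma\circ T^{-j}$ at the two points are $G^-\gamma$ and $G^-g^0\gamma$, where $\gamma=\gamma(T^{-j}x)$ is bounded. They are uniformly close.

\medskip

\noindent\emph{Step 3.} The atom of $\zeta_2$ through $x$ has the form $\Delta_xx$, with $\Delta_x\subset O\cap G^-$. By (4) and the Borel--Cantelli lemma, $\Delta_x$ is a neighborhood of $e$ in $G^-$ for almost every $x$. By Proposition~\ref{stable}, $\zeta_2$ agrees up to a null set with the partition $\zeta$ whose atoms are the sets $(\Delta_x\cap Q^-)x$. Let $\omega(x)\in(0,\infty)$ be the Haar measure of $\Delta_x\cap Q^-$. Let $m_x$ be the normalized Haar measure on $\zeta(x)$, and let $\mu_x^\zeta$ be the conditional measure of $\mu$.

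For $k\geq1$ we have
$$0\leq-\log m_x\big((T^k\zeta)(x)\big)=k\lambda+\log\omega(x)-\log\omega(T^{-k}x).$$
A measurable coboundary which is bounded below has zero integral. By Steps 1 and 2 and the concavity of the logarithm,
$$k\lambda\leq\mathrm H(T^k\zeta\mid\zeta)\leq\int-\log m_x\big((T^k\zeta)(x)\big)\,d\mu(x)=k\lambda.$$
Equality forces $\mu_x^\zeta$ and $m_x$ to agree on the finite partition of $\zeta(x)$ induced by $T^k\zeta$. These partitions increase with $k$ and separate points, so $\mu_x^\zeta=m_x$ almost everywhere.

By $T$-invariance, the conditional measures on the atoms of $T^{-k}\zeta$ are also Haar measures. Given $g\in Q^-$, the atom of $x$ contains $gx$ and $g^{-1}x$, through the coordinates given by $Q^-$, outside a set whose measure tends to $0$ as $k\to\infty$. Therefore $g\mu=\mu$.
\end{proof}

\begin{remark}
When $X=G/\Gamma$ with $\Gamma$ any discrete subgroup, the last proof can be replaced by the entropy theorem \cite[Theorem 9.7]{MT}. Together with Theorem~\ref{main} and Proposition~\ref{stable}, this recovers Ratner's classification for real algebraic groups without the assumption of compactness.
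\end{remark}

\end{document}
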